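\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand \A{{\mathbb A}}
\newcommand \bs{\backslash}
\newcommand \Cl{\operatorname{Cl}}
\newcommand \CO{\mathcal{O}}
\newcommand \CS{\mathcal{S}}
\newcommand \eps{\varepsilon}
\newcommand \fin{\mathrm{fin}}
\newcommand \fa{\mathfrak a}
\newcommand \fl{\mathfrak l}
\newcommand \fL{\mathfrak L}
\newcommand \fn{\mathfrak n}
\newcommand \fp{\mathfrak p}
\newcommand \fq{\mathfrak q}
\newcommand \La{\Lambda}
\newcommand \Om{\Omega}
\newcommand \Per{\operatorname{Per}}
\newcommand \Q{{\mathbb Q}}
\newcommand \R{{\mathbb R}}
\newcommand \SO{\operatorname{SO}}
\newcommand \Z{{\mathbb Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

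\begin{document}

\title{Indivisibility of class numbers in mixed signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} For every odd prime $p$ and every signature of degree $4$, $6$ or $8$ with both real and complex places, we prove that infinitely many number fields of that signature have class number prime to $p$.
In each higher even degree the same holds for all but finitely many $p$.

\tableofcontents

\newpage
\section*{Introduction}

This paper establishes indivisibility of class numbers for fields of \emph{mixed signature}, that is, for number fields which have real as well as complex places.
The heuristics of Cohen and Martinet \cite{CM} lead one to expect that, for a given prime $p$ and a given signature of degree at least two, infinitely many fields have class number prime to $p$.
To our knowledge this was not known for any mixed signature and any $p\ge 5$, apart from families supplied by genus theory, in which $p$ divides the degree of the normal closure.

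Imaginary quadratic fields are treated in \cite{Hartung,KO,Wiles} and real quadratic fields in \cite{Ono,Byeon,LM}.
For CM extensions of totally real fields see \cite{Naito,Takai,Hoang}.
Counting methods cover all signatures for $p=2$, see \cite{HSV,Siad}, and relative quadratic extensions for $p=3$, see \cite{DW}.

Write $h(K)$ for the class number of a number field $K$ and $v_p$ for the $p$-adic valuation.

\medskip
{\bf Theorem.} (Indivisibility Theorem)
{\it Let $F$ be a totally real field and $K_0$ a quadratic extension of $F$ of mixed signature.
Let $p$ be an odd prime and $S_0$ a finite set of primes of $F$.
Then there are infinitely many quadratic extensions $K/F$ which have the same completions as $K_0$ at the real places of $F$ and at the primes in $S_0$, and which satisfy
$$
v_p(h(K))\le v_p(h(K_0)).
$$}

{\bf Corollary.}
{\it Let $(r_1,r_2)$ be a signature with $r_1,r_2\ge 1$ whose degree $n=r_1+2r_2$ is even.
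For all but finitely many primes $p$ there are infinitely many number fields of signature $(r_1,r_2)$ with class number prime to $p$.
If $n\le 8$, this holds for every odd prime $p$.}

\medskip
Together with \cite{Siad} for $p=2$, this settles the question for the signatures
$$
(2,1),\quad (2,2),\quad (4,1),\quad (2,3),\quad (4,2),\quad (6,1).
$$
For $n\ge 10$ we do not remove the finitely many exceptional primes.
We prove nothing in odd degree, and we give no lower bound for the number of fields of bounded discriminant.

The proof rests on a class number relation modulo a power of $p$.
We intersect two special cycles in a compact quotient of a product of hyperbolic $3$-spaces and evaluate a torsion cohomology class on the intersection.
The result is a finite sum over quadratic extensions $K/F$, in which the term of $K$ is divisible by the $p$-part of $h(K)/h(F)$.
If $K_0$ were the only field to contribute, these sums would form an infinite diagonal matrix with non-zero diagonal entries.
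This is impossible, as the cycles lie in a finite homology group.
No modular forms are needed.

The use of a class number relation for such questions goes back to Hartung \cite{Hartung}.
The cycles are those of Kudla and Millson \cite{KM}, in the adelic form of \cite{Kudla}, and the control of an intersection by means of a deep congruence level is due to Millson and Raghunathan \cite{MR}.
The closest earlier work is that of Lecouturier and Maire \cite{LM}.
For real quadratic fields they study the class number times a discrete logarithm of the fundamental unit, and they pass from one field where this product is prime to $p$ to infinitely many, using forms of weight $3/2$.
Our periods generalize this product, the logarithm being replaced with a regulator of the kind introduced by Gross \cite{Gross}.
In the CM case, a bound for the valuation in terms of an initial datum is given in \cite{Hoang}.

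\section{Norm one tori}
\subsection*{Class numbers}

Throughout, $F$ is a totally real field with ring of integers $\CO$ and ring of finite adeles $\A_\fin$.
We fix an odd prime $p$ and put $R=\Z/p^k$, where $k\ge 1$ will be specified later.
We also fix a non-empty proper subset $\Sigma$ of the set of real places of $F$ and put $r=|\Sigma|$.

\begin{definition}
A quadratic extension $K/F$ is \emph{of type $\Sigma$}, if $\Sigma$ is the set of real places which split in $K$.
For such $K$ let $T=T_K$ be the $F$-torus of elements of norm one in $K$.
Let $C_K=\prod_\fp C_{K,\fp}$ be the maximal compact subgroup of $T(\A_\fin)$, which consists of the units of norm one.
Let $h(T)$ be the order of
$$
\Cl(T)=T(F)\bs T(\A_\fin)/C_K.
$$
Let $\La_K$ be the group of units of $K$ which have norm one over $F$ and are positive at all real places of $K$.
By Dirichlet's theorem it is free abelian of rank $r$. We fix a basis $\eps_1,\dots,\eps_r$.
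\end{definition}

\begin{lemma}\label{classno}
One has $v_p(h(T))=v_p(h(K))-v_p(h(F))$.
\end{lemma}

\begin{proof}
Denote the conjugation of $K/F$ by a bar.
Then $T(\A_\fin)/C_K$ is the group of fractional ideals $\fa$ of $K$ with $\fa\bar\fa=(1)$.
There are homomorphisms
$$
i:\Cl(T)\to\Cl(K),\ \fa\mapsto\fa,\qquad j:\Cl(K)\to\Cl(T),\ \fa\mapsto\fa/\bar\fa.
$$
The map $ji$ is squaring, and so is $ij$ on the classes inverted by conjugation.
As $p$ is odd, $i$ identifies the $p$-part of $\Cl(T)$ with the $(-1)$-eigenspace of the $p$-part of $\Cl(K)$.
In the same way, norm and extension of ideals identify the $(+1)$-eigenspace with the $p$-part of $\Cl(F)$.
\end{proof}

\subsection*{Periods}

Put $T_\Sigma=\prod_{\sigma\in\Sigma}T(F_\sigma)\cong(\R^\times)^r$ and fix a translation invariant orientation of this group.
For an open subgroup $C\subset C_K$ let
$$
M_C=T(F)\bs\big(T_\Sigma\times T(\A_\fin)/C\big).
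$$
This is an oriented compact abelian Lie group.
Its identity component is the $r$-dimensional torus $T_\Sigma^0/\La_C$, where $\La_C=\La_K\cap C$.

Let $\psi:C\to R$ be a continuous homomorphism.
Since $T(F)$ injects into $T_\Sigma$, the map $M_{\ker\psi}\to M_C$ is a principal bundle with group $C/\ker\psi\subset R$.
So it defines a class $[\psi]\in H^1(M_C,R)$.
This class is translation invariant.
We normalize signs so that on the identity component it is the homomorphism $\psi|_{\La_C}$.

\begin{definition}
For a tuple $\psi=(\psi_1,\dots,\psi_r)$ of such homomorphisms define the \emph{period}
$$
\Per(C,\psi)=\big\langle[\psi_1]\cup\dots\cup[\psi_r],[M_C]\big\rangle\in R.
$$
\end{definition}

\begin{lemma}\label{period}
\begin{enumerate}[\rm (a)]
\item $\Per(C,\psi)$ lies in $h(T)R$.
\item If the $\psi_a$ are restrictions of homomorphisms defined on $C_K$, then
$$
\Per(C,\psi)=\pm 2^e\,h(T)\,[C_K:C]\,\det\big(\psi_a(\eps_b)\big)_{a,b},
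$$
where the sign and the integer $e\ge 0$ do not depend on $C$ or $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By translation invariance, all components of $M_C$ contribute the same amount.
So, with a basis $\eta_1,\dots,\eta_r$ of $\La_C$ compatible with the orientation,
$$
\Per(C,\psi)=|\pi_0(M_C)|\,\det\big(\psi_a(\eta_b)\big).
$$
The group $\pi_0(M_C)=T(F)\bs(\pi_0(T_\Sigma)\times T(\A_\fin)/C)$ surjects onto $\Cl(T)$, which gives (a).

For $C=C_K$ the kernel of this surjection is a quotient of $\pi_0(T_\Sigma)$, so it has order $2^e$ for some $e$.
The kernel of $\pi_0(M_C)\to\pi_0(M_{C_K})$ is $C_K/C\La_K$, which has order $[C_K:C]/[\La_K:\La_C]$.
In the situation of (b) one has
$$
\det\big(\psi_a(\eta_b)\big)=\pm[\La_K:\La_C]\det\big(\psi_a(\eps_b)\big),
$$
the sign being given by the orientation of the basis $(\eps_b)$. This proves (b).
\end{proof}

\subsection*{Auxiliary primes}

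For a prime $\fl$ of $F$ which splits in $K$, write $T(\CO/\fl)$ for the group of elements of norm one in $\CO_K/\fl\CO_K$.
It is isomorphic to $(\CO_K/\fL)^\times$ for either prime $\fL$ above $\fl$.

\begin{lemma}\label{kummer}
Outside any given finite set there are distinct primes $\fl_1,\dots,\fl_r$ of $F$, split in $K$, and homomorphisms $\chi_a:T(\CO/\fl_a)\to R$, such that $\det(\chi_a(\eps_b))$ is a unit in $R$.
\end{lemma}

\begin{proof}
Let $\eps\in\La_K\smallsetminus\La_K^p$.
Since $p$ is odd and $F$ is real, a $p$-th root of $\eps$ in $K$ would lie in $\La_K$.
So there is none, and $K(\eps^{1/p})$ has degree $p$ over $K$.
As $K$ has a real place, it does not contain $\mu_p$.
Hence $K(\eps^{1/p})/K$ is not Galois, and $\eps$ is not a $p$-th power in the abelian extension $K'=K(\mu_{p^k})$.

By Chebotarev's theorem there are infinitely many primes of $K'$, unramified and of degree one over $\Q$, modulo which $\eps$ is not a $p$-th power.
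The prime $\fl$ of $F$ below such a prime splits in $K$, and $T(\CO/\fl)$ is cyclic of order divisible by $p^k$.
Any surjection $\chi:T(\CO/\fl)\to R$ satisfies $\chi(\eps)\not\equiv 0\bmod p$.

We choose the $\fl_a$ and $\chi_a$ one after the other, each time taking for $\eps$ an element on which the previous $\chi_a$ vanish modulo $p$.
After $r$ steps the resulting map $\La_K/\La_K^p\to(\Z/p)^r$ is injective.
\end{proof}

\section{Special cycles for SO(4)}
\subsection*{The manifold}

Let $V$ be a four-dimensional vector space over $F$ with a symmetric bilinear form $(\cdot,\cdot)$, and put $Q(x)=(x,x)$.
We assume that $V$ has signature $(3,1)$ at the places in $\Sigma$ and is positive definite at the other real places.
In particular $V$ is anisotropic.
Put $G=\SO(V)$ and
$$
X=\prod_{\sigma\in\Sigma}\{z_\sigma\in V_\sigma: Q(z_\sigma)=-1\}.
$$
Each factor is a hyperboloid of two sheets.
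The group $G(F\otimes\R)$ acts transitively on $X$ with compact stabilizers.
It preserves the orientation obtained by contracting a volume form of $V_\sigma$ with $z_\sigma$ in each factor.

Let $U=\prod_\fp U_\fp\subset G(\A_\fin)$ be a compact open subgroup such that at least one $U_\fp$ is torsion-free.
The stabilizers of $G(F)$ on $X\times G(\A_\fin)/U$ are finite and embed into that $U_\fp$, so they are trivial.
As $G$ is anisotropic,
$$
Y=G(F)\bs\big(X\times G(\A_\fin)/U\big)
$$
is a compact oriented manifold of dimension $3r$.

Let $\chi=(\chi_1,\dots,\chi_r)$ be a tuple of continuous homomorphisms $U\to R$.
As in the case of tori, the covering of level $\ker\chi_a$ defines a class $[\chi_a]\in H^1(Y,R)$. We put
$$
c=[\chi_1]\cup\dots\cup[\chi_r]\in H^r(Y,R).
$$

\begin{definition}
For $x\in V$ let $X_x$ be the set of all $z\in X$ with $(z_\sigma,x)=0$ for every $\sigma\in\Sigma$.
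For totally positive $m\in F$ and a $U$-stable compact open set $\Om\subset V\otimes_F\A_\fin$ define the \emph{special cycle}
$$
Z(m,\Om)=G(F)\bs\big\{(x,z,gU): x\in V,\ Q(x)=m,\ z\in X_x,\ g^{-1}x\in\Om\big\}.
$$
\end{definition}

The natural map $Z(m,\Om)\to Y$ is an immersion of codimension $r$.
The functions $z\mapsto(z_\sigma,x)$ trivialize its normal bundle, so $Z(m,\Om)$ is oriented.
If $g$ is fixed and $z$ ranges over a compact set, then $x$ is confined to a lattice and, since $z_\sigma^\perp$ is positive definite, to a bounded set.
So the map is proper, $Z(m,\Om)$ is compact, and we get a class $[Z(m,\Om)]\in H_{2r}(Y,R)$.

For two special cycles we use the intersection product $H_{2r}\times H_{2r}\to H_r$ to define
$$
I(Z,Z')=\big\langle c,[Z]\cdot[Z']\big\rangle\in R.
$$

\subsection*{The intersection formula}

Let $Z=Z(m,\Om)$ and $Z'=Z(m',\Om')$.

\begin{definition}
An element $\beta\in F$ is \emph{relevant} for $(Z,Z')$, if $\Delta=mm'-\beta^2$ is totally positive and there are $x,y\in V$ with
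$$
Q(x)=m,\qquad Q(y)=m',\qquad (x,y)=\beta,
$$
for which the set
$$
\CS_\beta=\{gU\in G(\A_\fin)/U: g^{-1}x\in\Om,\ g^{-1}y\in\Om'\}
$$
is not empty.
\end{definition}

For each relevant $\beta$ we fix such a pair.
Let $W$ be its orthogonal complement.
This is a plane which is indefinite at $\Sigma$ and definite at the other real places.
The stabilizer of the pair in $G$ is $T_\beta=\SO(W)$.
We identify it with the norm one torus of the field
$$
K_\beta=F\big(\sqrt{-\det W}\big)=F\big(\sqrt{-\Delta\det V}\big),
$$
which is of type $\Sigma$.
For $gU\in\CS_\beta$ put
$$
C_g=T_\beta(\A_\fin)\cap gUg^{-1},\qquad \chi^g(t)=\chi(g^{-1}tg),\quad t\in C_g.
$$
Both depend only on the $T_\beta(\A_\fin)$-orbit of $gU$.

\begin{proposition}\label{formula}
Suppose that no $\beta\in F$ with $\beta^2=mm'$ is the inner product of an element of $\Om$ with an element of $\Om'$. Then
$$
I(Z,Z')=\sum_{\beta\ \mathrm{relevant}}\ \ \sum_{g\in T_\beta(\A_\fin)\bs\CS_\beta}\Per(C_g,\chi^g).
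$$
The sums are finite, and for given $\beta$ all periods refer to the same orientation of $T_{\beta,\Sigma}$.
\end{proposition}

\begin{proof}
As $G(F)$ acts freely on $X\times G(\A_\fin)/U$, the fibre product $Z\times_YZ'$ is the quotient by $G(F)$ of the set of all $(x,y,z,gU)$ with
$$
Q(x)=m,\quad Q(y)=m',\quad z\in X_x\cap X_y,\quad g^{-1}x\in\Om,\quad g^{-1}y\in\Om'.
$$
By assumption $x$ and $y$ are linearly independent.
They lie in the tangent space $z_\sigma^\perp$ of each factor of $X$, where they are the normal vectors of the two cycles.
So the cycles are transversal and the fibre product represents $[Z]\cdot[Z']$.
Further, the plane spanned by $x$ and $y$ is positive definite at all real places, so their inner product $\beta$ is relevant.

By Witt's theorem, $G(F)$ acts transitively on the pairs with given $\beta$; the determinant can be adjusted by a reflection in $W$.
So the part of the fibre product which belongs to $\beta$ is
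$$
T_\beta(F)\bs\big((X_x\cap X_y)\times\CS_\beta\big).
$$
The set $X_x\cap X_y$ is the product of the hyperbolas $Q=-1$ in the planes $W_\sigma$, and $T_{\beta,\Sigma}$ acts simply transitively on it.
Its orientation is determined by that of $X$ and by the functions $(z_\sigma,x)$, $(z_\sigma,y)$.
Hence it is invariant under $T_{\beta,\Sigma}$ and does not depend on $g$.
The $T_\beta(\A_\fin)$-orbit of $gU$ thus contributes an oriented copy of $M_{C_g}$.
By compactness there are finitely many copies in total.

Finally, the map $(z,t)\mapsto(z,tg)$ intertwines right translation by $s\in C_g$ with right translation by $g^{-1}sg\in U$.
So $[\chi_a]$ pulls back to $[\chi_a^g]$ on $M_{C_g}$.
\end{proof}

\section{The test cycles}
\subsection*{The level}

Let $K_0=F(\sqrt\delta)$ be of type $\Sigma$, write $T_0=T_{K_0}$, and specify
$$
k=v_p(h(T_0))+1.
$$
Choose a positive integer $D$ such that $E=F(\sqrt{-D})$ is not contained in $F(\mu_p)$. Put
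$$
V=Fe_1\oplus Fe_2\oplus K_0,\qquad Q(ae_1+be_2+w)=a^2+Db^2+w\bar w.
$$
This space has the required signatures, and $\det V=-D\delta$ modulo squares.
The torus $T_0$, acting on $K_0$ by multiplication, is the stabilizer of the pair $e_1,e_2$.
Let
$$
L=\CO e_1\oplus\CO e_2\oplus\CO_{K_0},
$$
and write $\SO(L_\fp)$ for the stabilizer of $L_\fp$ in $G(F_\fp)$.

Let $S_0$ be a finite set of primes of $F$ which contains those dividing $2Dp$ and those ramified in $K_0$.
Outside $S_0$ the lattice $L$ is unimodular.
Choose $\fl_1,\dots,\fl_r\notin S_0$ and $\chi_1,\dots,\chi_r$ by Lemma \ref{kummer}, applied to $K_0$.
Choose a further prime $\fq\notin S_0$, different from the $\fl_a$, which is unramified over $\Q$, splits in $K_0$, and satisfies $N\fq\not\equiv 1\bmod p$.
It exists because $\mu_p\not\subset K_0$. Put
$$
S=S_0\cup\{\fl_1,\dots,\fl_r,\fq\}.
$$
For $\fp\ne\fq$ let $U_\fp^0=\SO(L_\fp)$.
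Let $U_\fq^0$ be the kernel of reduction modulo $\fq$ on $\SO(L_\fq)$.
It is torsion-free, as $\fq$ is odd and unramified over $\Q$.

\begin{lemma}\label{level}
There is an ideal $\fn\subset 4D\CO$, whose set of prime divisors is $S$, with the following property.
If $\fp\in S$ and if $x\in e_1+\fn L_\fp$, $y\in e_2+\fn L_\fp$ have the same Gram matrix as $e_1,e_2$, then $x=ue_1$ and $y=ue_2$ for some $u\in U_\fp^0$.
\end{lemma}

\begin{proof}
By Witt's theorem, $G(F_\fp)$ acts transitively on the locally compact space of pairs with this Gram matrix.
So the orbit map is open, and the $U_\fp^0$-orbit of the pair $e_1,e_2$ is a neighbourhood of this pair.
It suffices to take $\fn$ divisible by a high power of each $\fp\in S$.
\end{proof}

With $\widehat L=\prod_\fp L_\fp$ we set
$$
\Om=e_1+\fn\widehat L,\qquad \Om'=e_2+\fn\widehat L,
$$
and we let $U=\prod_\fp U_\fp$ be the subgroup of $\prod_\fp U_\fp^0$ which stabilizes both sets.
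The element $u$ of Lemma \ref{level} then lies in $U_\fp$.
Moreover,
\begin{equation}\label{index}
\big[C_{K_0,\fp}:T_0(F_\fp)\cap U_\fp\big]=\begin{cases}1&\fp\ne\fq,\\ N\fq-1&\fp=\fq.\end{cases}
\end{equation}

Modulo $\fl_a$, an element of $U$ fixes $e_1$ and $e_2$.
So it acts on their orthogonal complement $\CO_{K_0}/\fl_a\CO_{K_0}$ by an element of $T_0(\CO/\fl_a)$.
By composition, $\chi_a$ becomes a homomorphism $U\to R$.
We use these $U$ and $\chi$ to define the manifold $Y$ and the class $c$.

\subsection*{A sequence of cycles}

\begin{lemma}\label{primes}
There are distinct primes $\fp_0,\fp_1,\fp_2,\dots$ outside $S$, inert in $K_0$ and in $E$, with $N\fp_i\equiv 1\bmod p$, such that for every $i\ge 1$ the ideal $\fp_0\fp_i$ has a totally positive generator $\pi_i\equiv 1\bmod 4\fn$.
\end{lemma}

\begin{proof}
The field $E(\mu_p)$ is CM, so it has no subfield of mixed signature and does not contain $K_0$.
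Since also $E\not\subset F(\mu_p)$, there is an automorphism $\tau$ of $K_0E(\mu_p)$ which is trivial on $F(\mu_p)$ and non-trivial on both $E$ and $K_0$.
Extend $\tau$ to the compositum with the narrow ray class field of $F$ modulo $4\fn$.
This compositum is abelian over $F$.
Take $\fp_0$ with Frobenius $\tau^{-1}$ and $\fp_1,\fp_2,\dots$ with Frobenius $\tau$.
\end{proof}

For $i,j\ge 1$ we put
$$
Z_i=Z(\pi_i,\Om),\qquad Z_j'=Z(D\pi_j,\Om').
$$
Note that all these cycles lie in the same manifold $Y$.

As $(L,L)\subset\frac12\CO$ and $2\mid\fn$, an element $\beta\in F$ which is the inner product of an element of $\Om$ with one of $\Om'$ lies in $\fn$.
For $\beta\in\fn$ we have
\begin{equation}\label{congr}
\pi_i\pi_j-\beta^2/D\equiv 1\mod 4\fn.
\end{equation}
In particular $\beta^2\ne D\pi_i\pi_j$, so Proposition \ref{formula} applies to $(Z_i,Z_j')$.
The fields which occur are
$$
K_\beta=F\Big(\sqrt{\delta\,(\pi_i\pi_j-\beta^2/D)}\Big).
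$$
We shall use that for $\fp\in S$ every element of $1+4\fn\CO_\fp$ is the square of an element of $1+\fn\CO_\fp$.
Indeed, for $a\in\fn\CO_\fp$ Hensel's lemma gives $s\in\fn\CO_\fp$ with $s^2+s=a$, and then $1+4a=(1+2s)^2$.

\subsection*{The geometric side}

\begin{lemma}\label{fields}
Let $\beta$ be relevant for $(Z_i,Z_j')$.
Then $K_\beta$ has the same completions as $K_0$ at all primes in $S$.
It is isomorphic to $K_0$ over $F$ only if $i=j$ and $\beta=0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{congr}.
Suppose that $K_\beta\cong K_0$ and put $b=\beta/D\in4\CO$. Then
$$
\pi_i\pi_j=t^2+Db^2
$$
for some $t\in\CO$, so $\pi_i\pi_j$ is the norm of $\alpha=t+b\sqrt{-D}\in\CO_E$.
An inert prime divides a norm to an even power, hence $i=j$.
As $\fp_0$ and $\fp_i$ are inert, $\pi_i$ then divides $\alpha$ and its conjugate, hence also $2b\sqrt{-D}$.
Since $\pi_i$ is prime to $2D$, we get $b/\pi_i\in4\CO$.
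On the other hand $|b/\pi_i|\le 1$ at every real place.
So $b/4\pi_i$ is an algebraic integer all of whose conjugates have absolute value less than one, and $b=0$.
\end{proof}

\begin{proposition}\label{diagonal}
The element $\beta=0$ is relevant for $(Z_i,Z_i')$.
Its contribution to $I(Z_i,Z_i')$ is $h(T_0)$ times a unit of $R$. In particular, this contribution is not zero.
\end{proposition}

\begin{proof}
Write $\pi=\pi_i$.
We use the fact that unimodular lattices at an odd prime are classified by rank and determinant, see \cite[92:1]{OMeara}.
Such a lattice admits a reflection, so the unimodular lattices in a given quadratic space form a single orbit under its special orthogonal group.

First we check that $V$ represents the diagonal form $\langle\pi,D\pi\rangle$ at every place.
At the real places and at the primes in $S$ this holds because $\pi$ is a square.
At a prime $\fp\notin S$ with $\fp\nmid\pi$ the form is isometric to $\langle1,D\rangle$.
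If $\fp\mid\pi$, then $\fp$ is inert in $E$ and $K_0$, so $-D\delta$ is a square in $F_\fp$.
As $L_\fp$ is unimodular, $V_\fp$ is then a sum of two hyperbolic planes and represents every binary form.
By the Hasse--Minkowski theorem there are orthogonal $x,y\in V$ with $Q(x)=\pi$ and $Q(y)=D\pi$.

Let $W$ be their orthogonal complement and $T=\SO(W)$, which is isomorphic to $T_0$.
The set $\CS_0$ is the restricted product of the sets
$$
\CS_{0,\fp}=\{gU_\fp: g^{-1}x\in\Om_\fp,\ g^{-1}y\in\Om_\fp'\}.
$$
With $C_\fp$ denoting the maximal compact subgroup of $T(F_\fp)$, we compute
$$
n_\fp=\sum_{g\in T(F_\fp)\bs\CS_{0,\fp}}\big[C_\fp:T(F_\fp)\cap gU_\fp g^{-1}\big].
$$

\emph{Case 1: $\fp\in S$.}
Write $\pi=\lambda^2$ with $\lambda\in 1+\fn\CO_\fp$.
Multiplication by $\lambda^{\pm1}$ preserves $\Om_\fp$ and $\Om_\fp'$.
By Lemma \ref{level}, the coset $gU_\fp$ lies in $\CS_{0,\fp}$ if and only if the pair $g^{-1}x,g^{-1}y$ is in the $U_\fp$-orbit of the pair $\lambda e_1,\lambda e_2$.
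So $\CS_{0,\fp}$ is a single $T(F_\fp)$-orbit.
It is represented by any $g_\fp\in G(F_\fp)$ which maps $\lambda e_1$ to $x$ and $\lambda e_2$ to $y$.
Then $g_\fp^{-1}Tg_\fp=T_0$, and \eqref{index} gives $n_\fq=N\fq-1$ and $n_\fp=1$ for $\fp\ne\fq$.

For $\fp\notin S$ the map $gU_\fp\mapsto gL_\fp$ identifies $\CS_{0,\fp}$ with the set of unimodular lattices $L'\subset V_\fp$ which contain $P=\CO_\fp x\oplus\CO_\fp y$.

\emph{Case 2: $\fp\notin S$ and $\fp\nmid\pi$.}
Here $P$ is unimodular, so $L'=P\oplus P'$ with a unimodular lattice $P'\subset W_\fp$.
By Witt cancellation, $W_\fp$ is isometric to $K_0\otimes F_\fp$ with the norm form.
Hence such $P'$ exist, they form one $T(F_\fp)$-orbit, and each has stabilizer $C_\fp$.
So $n_\fp=1$.

\emph{Case 3: $\fp\mid\pi$.}
Here $T(F_\fp)$ is compact, so $n_\fp$ is the number of lattices $L'$.
As $V_\fp$ is hyperbolic, $W_\fp$ has an orthogonal basis $x',y'$ with $Q(x')=-\pi$ and $Q(y')=-D\pi$.
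Let $P'$ be the lattice spanned by this basis.
The dual lattices of $P$ and $P'$ are $\pi^{-1}P$ and $\pi^{-1}P'$.

Write a given $v\in L'$ as $v_1+v_2$ with $v_1\in F_\fp P$ and $v_2\in W_\fp$.
From $P\subset L'$ we get $v_1\in\pi^{-1}P$, hence $Q(v_2)=Q(v)-Q(v_1)\in\pi^{-1}\CO_\fp$.
The form $\langle1,D\rangle$ is anisotropic modulo $\fp$, so this forces $v_2\in\pi^{-1}P'$.
Since $L'$ is self-dual, we conclude
$$
P\oplus P'\ \subset\ L'\ \subset\ \pi^{-1}(P\oplus P').
$$
The unimodular lattices between these two correspond to the totally isotropic planes in the quotient $\pi^{-1}(P\oplus P')/(P\oplus P')$, equipped with the form $\pi Q\bmod\fp$.
This is the split space $\langle1,D,-1,-D\rangle$ over $\CO/\fp$.
It contains two families of $N\fp+1$ such planes, so
$$
n_\fp=2(N\fp+1)\equiv 4\mod p.
$$

In particular $\CS_0$ is not empty, and $\beta=0$ is relevant.
By Case 1, the homomorphism $\chi_a^g$ is, for every $gU\in\CS_0$, the restriction of
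$$
t\mapsto\chi_a\big(g_{\fl_a}^{-1}t_{\fl_a}g_{\fl_a}\big),
$$
which is defined on all of $\prod_\fp C_\fp$.
Identify $T$ with $T_0$ over $F$.
Conjugation by $g_{\fl_a}$ then becomes an automorphism of a one-dimensional algebraic torus, so it is $t\mapsto t^{\pm1}$.
Thus $\chi_a^g=\pm\chi_a$, with a sign independent of $g$.
By Lemma \ref{period}(b) the contribution of $\beta=0$ equals
$$
\pm2^e\,h(T_0)\,\det\big(\chi_a(\eps_b)\big)\prod_\fp n_\fp.
$$
The determinant is a unit by Lemma \ref{kummer}, and $\prod_\fp n_\fp\equiv16(N\fq-1)\not\equiv0\bmod p$.
Finally, $h(T_0)\ne0$ in $R$ by the choice of $k$.
\end{proof}

\section{Indivisibility Theorem}
\subsection*{A finiteness argument}

\begin{theorem}[Indivisibility Theorem]\label{main}
Let $K_0$ be a quadratic extension of mixed signature of the totally real field $F$.
Let $p$ be an odd prime and $S_0$ a finite set of primes of $F$.
There are infinitely many quadratic extensions $K/F$ which have the same completions as $K_0$ at the real places and at the primes in $S_0$, and which satisfy
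$$
v_p(h(K))\le v_p(h(K_0)).
$$
\end{theorem}

\begin{proof}
It suffices to find, for every $S_0$, one such field $K\not\cong K_0$.
Indeed, having found $K_1,\dots,K_s$, we add to $S_0$, for each $l$, a prime at which $K_l$ and $K_0$ have different completions, and obtain a new field.

We enlarge $S_0$ as in the previous section and suppose that there is no such $K$.
Let $\beta$ be relevant for $(Z_i,Z_j')$, where $i\ne j$ or $\beta\ne0$.
By Lemma \ref{fields}, the field $K_\beta$ has the prescribed completions and is different from $K_0$.
So $v_p(h(K_\beta))>v_p(h(K_0))$, and Lemma \ref{classno} shows that $p^k$ divides $h(T_\beta)$.
By Lemma \ref{period}(a) all periods attached to $\beta$ vanish.
Propositions \ref{formula} and \ref{diagonal} now give
$$
I(Z_i,Z_j')=0\quad\text{for } i\ne j,\qquad\qquad I(Z_i,Z_i')\ne0.
$$
But $Y$ is a compact manifold and $R$ is finite, so the group $H_{2r}(Y,R)$ is finite.
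Hence there are $i\ne j$ with $[Z_i']=[Z_j']$.
For these we have $I(Z_i,Z_i')=I(Z_i,Z_j')$, a contradiction.
\end{proof}

A number field receives only finitely many embeddings of $F$.
So the fields in the theorem also fall into infinitely many isomorphism classes over $\Q$.

\subsection*{Application to given signatures}

\begin{corollary}
Let $r_1,r_2\ge1$ and let $n=r_1+2r_2$ be even.
\begin{enumerate}[\rm (a)]
\item There is an integer $H\ge1$ such that, for every odd prime $p$, infinitely many number fields $K$ of signature $(r_1,r_2)$ satisfy $v_p(h(K))\le v_p(H)$.
In particular, if $p\nmid 2H$, infinitely many of them have class number prime to $p$.
\item If $n\le8$, then for every odd prime $p$ infinitely many number fields of signature $(r_1,r_2)$ have class number prime to $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Take a totally real field $F$ of degree $d=n/2$ and an element $\delta\in F^\times$ which is negative at exactly $r_2$ real places.
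Then $K_0=F(\sqrt\delta)$ has signature $(r_1,r_2)$.
Apply Theorem \ref{main} and put $H=h(K_0)$.

(b) We find $K_0$ such that $h(K_0)$ is a power of $2$.
The root discriminant of a field $M$ is $|d_M|^{1/[M:\Q]}$.
It does not change in an extension which is unramified at all finite primes.
By the unconditional discriminant bounds tabulated in \cite{Diaz}, see also \cite{Odlyzko}, a number field of degree at least $N$ has root discriminant larger than $B(N)$, where
$$
\begin{array}{c|cccccc}
N&4&6&8&12&18&24\\ \hline
B(N)&3.2&4.5&5.6&7.4&9.2&10.6
\end{array}
$$
For $d=2,3,4$ let $F$ be the totally real field of degree $d$ and discriminant $5$, $49$, $725$, respectively.
Its root discriminant is less than $2.24$, $3.66$, $5.19$, hence less than $B(2d)$.
So $F$ is its own narrow Hilbert class field and therefore has units of all signs.

Let $\delta$ be a unit which is negative at exactly $r_2$ real places.
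The relative discriminant of $K_0=F(\sqrt\delta)$ divides $4$.
So the root discriminant of $K_0$ is at most twice that of $F$.
It is thus less than $4.48$, $7.32$, $10.38$, respectively, hence less than $B(6d)$.
Consequently the Hilbert class field of $K_0$ has degree less than $6d$ over $\Q$, which means $h(K_0)\le2$.
\end{proof}

\end{document}
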